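\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Sp}{\mathbb{S}^2}

\begin{document}

\title[]{On the Discrepancy and the Wasserstein Distance of the Spherical Fibonacci Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fibonacci lattice, spherical cap discrepancy, Wasserstein distance, integration error, Riesz energy, exponential sums.}
\subjclass[2020]{11K38, 11L07, 11P21, 31C20, 49Q22, 65D32.}

\begin{abstract}
The Fibonacci lattice is a standard formula for placing $N$ points on the sphere. Its spherical cap discrepancy was known to be $O(N^{-1/2})$, the rate of random points, while experiments suggested $N^{-3/4}$ up to logarithms. We prove that the true order is
$$ D_\infty \asymp N^{-5/8}. $$
The exponent comes from circles having fourth order contact with the spirals of the lattice. Gluing three rotated copies removes this effect and gives explicit sets with $D_\infty \lesssim N^{-2/3}$. We also show that the Fibonacci lattice has the optimal order of Wasserstein distance $W_p$ for all $1\le p\le\infty$, of $L^2$ discrepancy and of integration error in $H^s$ for $1<s\le 2$, and we find the second term of its Riesz energy. On $\mathbb{T}^d$, we lower the factor $(\log N)^{1/2}$ in Beck's discrepancy bound for balls to $(\log N)^{1/2-1/(2d)}$.
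\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction}
Brown and Steinerberger \cite{BS} asked whether the classical point sets of number theory can be moved to the uniform measure at optimal cost. They confirmed this for Kronecker sequences on the torus, deduced bounds for numerical integration, and pointed to the sphere as a further setting. On the sphere, the classical construction is the Fibonacci lattice: go from pole to pole in steps of equal area and turn by the golden angle at every step. It performs very well in experiments \cite{ABD,HMS}, but little of this has been proved. We address three questions.
\begin{enumerate}
\item How well is the Fibonacci lattice distributed in spherical caps?
\item Can an explicit point set have a smaller order of cap discrepancy than random points?
\item Is the Fibonacci lattice optimal for transport, integration and energy?
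\end{enumerate}

\subsection{Setup.}
We describe points of $\Sp$ by their longitude $\varphi$ and height $z$, and write $r=\sqrt{1-z^2}$. The normalized surface measure is $d\sigma=d\varphi\,dz/(4\pi)$. Let $\|\cdot\|$ be the distance to the nearest integer. Throughout the paper, $0<c_0\le 1/2$ is fixed and $\alpha\in\mathbb{R}$ satisfies
\begin{equation}\label{dio}
h\|h\alpha\|\ge c_0\qquad\text{for all integers } 1\le h<N.
\end{equation}
For $\eta\in\{0,1/2\}$, let $P=\{x_0,\dots,x_{N-1}\}$ consist of the points with coordinates
$$ \varphi_n=2\pi n\alpha,\qquad z_n=1-\frac{2(n+\eta)}{N}. $$
The Fibonacci lattice is the case $\alpha=(\sqrt5-1)/2$ with $N$ arbitrary, or $\alpha=F_{j-1}/F_j$ with $N=F_j$. Both satisfy \eqref{dio} with $c_0=1/3$. Every badly approximable $\alpha$ is also covered.

A cap is a set $C(x,t)=\{y\in\Sp:\langle x,y\rangle\ge t\}$. With $\mu_P=N^{-1}\sum_n\delta_{x_n}$, the cap discrepancy is
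$$ D_\infty(P)=\sup_{x,t}\big|\mu_P(C(x,t))-\sigma(C(x,t))\big|, $$
and $D_2(P)$ is the norm of the same function in $L^2(d\sigma(x)\,dt)$. The Wasserstein distance $W_p(\mu_P,\sigma)$ is the least $L^p$ norm of the distance between $x$ and $y$ over all couplings of $\mu_P$ and $\sigma$. Every $N$-point set has $W_p\gtrsim N^{-1/2}$. Implied constants depend only on $c_0$ and, where they occur, on $s$ and $d$.

\subsection{Existing Results on Discrepancy.}
The optimal order is known up to a logarithm.

\begin{theorem}[Beck \cite{Beck1,Beck2}]
Every set of $N$ points on $\Sp$ has $D_\infty\gtrsim D_2\gtrsim N^{-3/4}$. There are sets with $D_\infty\lesssim N^{-3/4}(\log N)^{1/2}$.
\end{theorem}

The sets in the upper bound are found by a random choice. Sets given by a formula have stayed far behind. The Hecke orbits of Lubotzky, Phillips and Sarnak \cite{LPS} give $N^{-1/3}$ up to logarithms, and the following result reached the exponent $1/2$.

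\begin{theorem}[Aistleitner, Brauchart \& Dick \cite{ABD}]
For $N=F_j$, the Fibonacci lattice satisfies $D_\infty\lesssim N^{-1/2}$. Independent uniform points have discrepancy of order $N^{-1/2}$ in expectation.
\end{theorem}

The same rate holds for the Diamond ensemble \cite{Etayo} and for HEALPix points \cite{FHM}. We know of no explicit construction for which a better one has been proved. The experiments in \cite{ABD} suggested that the Fibonacci lattice attains $N^{-3/4}$ up to a power of $\log N$.

\subsection{Existing Results on Transport.}
The closest work is a recent continuation of \cite{BS}.

\begin{theorem}[Borda \& Giannoni \cite{BG}]
For $\eta=0$ and $1\le p<2$, one has $W_p(\mu_P,\sigma)\lesssim(2-p)^{-5/2}N^{-1/2}$.
\end{theorem}

They leave the case $p=2$ open. They also record as open the problem of showing that the Fibonacci lattice has smaller cap discrepancy and smaller Riesz energy than random points. All three problems are settled below.

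\section{Main Results}

\subsection{The Cap Discrepancy.}
The correct exponent lies halfway between the proved one and the expected one.

\begin{theorem}\label{main}
We have
$$ N^{-5/8}\lesssim D_\infty(P)\lesssim N^{-5/8}. $$
\end{theorem}

Both bounds hold for every $N$. Thus the Fibonacci lattice beats random points by a power of $N$, and it misses the optimal order by a power of $N$. A factor $N^{1/8}$ is hard to tell from a logarithm in a computation.

The reason for the exponent is geometric. The points of $P$ lie on about $\sqrt N$ parallel spirals $\varphi=mz+\text{const}$ with $|m|\asymp 1$. The geodesic curvature of such a spiral has a nondegenerate extremum in each hemisphere. There the osculating circle follows the spiral to fourth order, so it stays in one gap between spirals for a length $N^{-1/8}$. This unbalances $N^{1/2}\cdot N^{-1/8}=N^{3/8}$ points.

The effect of flat boundary points on lattice point counts in a fixed planar domain is classical; see Randol \cite{Randol} and Colin de Verdi\`ere \cite{CdV}. Here we need a bound that is uniform over all caps, although the coordinates $(\varphi,z)$ degenerate at the poles. We use that \eqref{dio} is insensitive to stretching one coordinate and shrinking the other, an idea familiar from admissible lattices \cite{Skr}.

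\subsection{Three Axes.}
The extrema of curvature occur only where $z^2\ge1/2$, so they can be avoided. For $i=1,2,3$, let $P_i$ be the copy of $P$ whose polar axis is the $i$-th coordinate axis, obtained by permuting coordinates cyclically. Let $R_i\subset\Sp$ be the region where $i$ is the first index of a coordinate of smallest absolute value. Put
$$ P^*=(P_1\cap R_1)\cup(P_2\cap R_2)\cup(P_3\cap R_3). $$

\begin{theorem}\label{three}
The set $P^*$ has $N+O(N^{1/3})$ points and $D_\infty(P^*)\lesssim N^{-2/3}$.
\end{theorem}

Adding or deleting arbitrary points gives exactly $N$ points with the same bound. This covers two thirds of the way from the exponent $1/2$ to Beck's $3/4$. We do not reach the optimal exponent: an explicit set with $D_\infty\lesssim N^{-3/4+\varepsilon}$ remains to be found.

\subsection{Transport.}
For transport nothing is lost, even in the strongest metric.

\begin{theorem}\label{transport}
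We have $W_\infty(\mu_P,\sigma)\lesssim N^{-1/2}$. Hence $W_p(\mu_P,\sigma)\asymp N^{-1/2}$ uniformly in $1\le p\le\infty$. Moreover, $|x_i-x_j|\gtrsim N^{-1/2}$ for $i\ne j$.
\end{theorem}

The separation is elementary and is included for later use.

\subsection{Integration.}
Write $\mathcal{E}(f)=\int f\,d\mu_P-\int f\,d\sigma$.

\begin{theorem}\label{integration}
Let $1<s\le2$ if $\eta=0$, and let $1<s\le3$ if $\eta=1/2$. Then
$$ |\mathcal{E}(f)|\lesssim N^{-s/2}\|f\|_{H^s(\Sp)}. $$
In particular, $D_2(P)\asymp N^{-3/4}$.
\end{theorem}

No rule with $N$ nodes has a better order, so $P$ is a QMC design in the sense of Brauchart, Saff, Sloan and Womersley \cite{BSSW}. For $\eta=0$ the range of $s$ is sharp, since $\mathcal{E}(z)=1/N$. The last assertion is the case $s=3/2$, because $D_2$ is comparable to the worst case error in $H^{3/2}$ by Stolarsky's invariance principle \cite{BD}.

\subsection{Energy.}
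For a lattice $\Gamma\subset\mathbb{R}^2$, let $\zeta(\Gamma,s)$ be the analytic continuation of $\sum_{v\in\Gamma\setminus\{0\}}|v|^{-s}$. For $0<n<N$, put $T_n=\sqrt{\pi N(1-z_n^2)}$ and
$$ \Gamma_n=\big\{\big(T_n(h\alpha+j),\,h/T_n\big):h,j\in\mathbb{Z}\big\},\qquad Z_N(s)=\frac1N\sum_{n=1}^{N-1}\zeta(\Gamma_n,s). $$
The lattice $\Gamma_n$ has covolume $1$ and describes $P$ near $x_n$.

\begin{theorem}\label{energy}
Let $-2<s<2$, $s\neq0$, and $I_s=2^{1-s}/(2-s)$. Then $Z_N(s)$ is bounded and
$$ \sum_{i\ne j}|x_i-x_j|^{-s}=I_sN^2+\big(Z_N(s)+o(1)\big)(4\pi)^{-s/2}N^{1+s/2}. $$
If $c_0=1/3$ and $0<s<2$, then $\limsup_{N\to\infty}Z_N(s)<0$.
\end{theorem}

Random points have expected energy $I_s(N^2-N)$. The second term for the Fibonacci lattice instead has the order and the sign of the second term for optimal configurations; see \cite{BHS}.

\subsection{The Flat Torus.}
On $\mathbb{T}^d$ the lines of a lattice are straight, and balls cannot osculate them. There a lattice can be used to improve the probabilistic bound itself. For the discrepancy with respect to balls, Beck's lower and upper bounds are $N^{-1/2-1/(2d)}$ and $N^{-1/2-1/(2d)}(\log N)^{1/2}$; see \cite{BC}.

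\begin{theorem}\label{torus}
For all $d,N\ge2$ there is a set $Y\subset\mathbb{T}^d$ of $N$ points such that every ball $B$ of radius less than $1/2$ satisfies
$$ \Big|\frac{\#(Y\cap B)}{N}-|B|\Big|\lesssim N^{-\frac12-\frac1{2d}}(\log N)^{\frac12-\frac1{2d}}. $$
\end{theorem}

The set is a grid whose points are moved at random by much less than the mesh size. Grids and their random perturbations were compared in mean square by Chen and Travaglini \cite{CT}. We are not aware of an earlier reduction of Beck's logarithmic factor for balls. For $d=2$ the new factor is $(\log N)^{1/4}$, as in Hardy's lower bound for the circle problem. We do not know whether it is necessary, or whether a similar gain is possible on the sphere.

\section{Proofs}

We may assume that $N$ is large.

\subsection{A sawtooth sum.}
Let $e(y)=e^{2\pi iy}$ and $b(y)=y-\lfloor y\rfloor-1/2$. At integers we allow $b$ to take any value in $[-1/2,1/2]$. We use three standard facts about sums over the integers in an interval $I$ of length $X$; see \cite[Chapter 2 and Appendix]{GK}.
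\begin{enumerate}
\item[(a)] For real $y_n$ and $H>0$,
$$ \Big|\sum_{n\in I} b(y_n)\Big|\lesssim\frac{X+1}{H}+\sum_{1\le h\le H}\frac1h\Big|\sum_{n\in I} e(hy_n)\Big|. $$
\item[(b)] If $g'$ is monotone and $\|g'\|\ge\delta$ on $I$, then $|\sum e(g(n))|\lesssim1/\delta$.
\item[(c)] If $\lambda\le|g''|\le2\lambda\le 2$ on $I$, then $|\sum e(g(n))|\lesssim X\lambda^{1/2}+\lambda^{-1/2}$.
\end{enumerate}

\begin{lemma}\label{saw}
Let $f\in C^2(I)$ have monotone derivative with $|f'|\le M$, where $N^{-7/4}\le M\le1$. Put $S=\sum_{n\in I}b(n\alpha-f(n))$. Then
\begin{equation}\label{flat}
|S|\lesssim XM^{1/2}+\log^2N.
\end{equation}
If in addition $\Lambda\le|f''|\le2\Lambda$ with $N^{-4}\le\Lambda\le1$, then
\begin{equation}\label{curved}
|S|\lesssim X\Lambda^{1/3}+M^{3/4}\Lambda^{-1/2}+\log^2N.
\end{equation}
\end{lemma}

\begin{proof}
Let $S_h=\sum_{n\in I}e(h(n\alpha-f(n)))$ and $H_0=(c_0/(2M))^{1/2}$. For $h\le H_0$ we have $hM\le\|h\alpha\|/2$, so (b) gives $|S_h|\lesssim1/\|h\alpha\|$. By \eqref{dio}, the numbers $h\alpha$ with $Y\le h<2Y$ are at distance $\gtrsim1/Y$ modulo $1$ from each other and from $0$. Therefore
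$$ \sum_{h\le H_0}\frac{|S_h|}{h}\lesssim\log^2N, $$
and (a) with $H=H_0$ proves \eqref{flat}.

For \eqref{curved} we take $H=\Lambda^{-1/3}$, and only $H_0<h\le H$ remains. Fix $y\in I$ and put $\beta=\alpha-f'(y)$. By Dirichlet's theorem there is a reduced fraction $p/q$ with $q\le M^{-1/2}$ and $|q\beta-p|\le M^{1/2}$. Then
$$ c_0/q\le\|q\alpha\|\le M^{1/2}+qM\le2M^{1/2}, $$
so $q\asymp M^{-1/2}\asymp H_0$. Since $|\beta-p/q|\le q^{-2}$, any $q$ consecutive multiples of $\beta$ lie, modulo $1$, within $1/q$ of the $q$ points of a translate of $q^{-1}\mathbb{Z}/\mathbb{Z}$, one for each point.

Consider a block $Y\le h<2Y$ with $H_0\le Y\le H$ and $h\le H$. The derivative of the phase of $S_h$ stays within $4YX\Lambda$ of $h\beta$. At most $O(Y^2X\Lambda+Y/q)$ values of $h$ satisfy $\|h\beta\|\le8YX\Lambda+2/q$, and to these we apply (c). For the others, (b) gives $|S_h|\lesssim1/\|h\beta\|$, and these bounds add up to $O(Y\log N)$. Altogether,
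$$ \sum_{h}\frac{|S_h|}{h}\lesssim X(Y\Lambda)^{1/2}+\frac{1}{q(Y\Lambda)^{1/2}}+\log N. $$
Summing over dyadic $Y$ gives $X\Lambda^{1/3}+q^{-3/2}\Lambda^{-1/2}+\log^2N$.
\end{proof}

\subsection{Circles and spirals.}
The highest and lowest points of a non-horizontal circle on $\Sp$ cut it into two open arcs, which we call branches. They are mirror images of each other, and each is a graph $\varphi=\varphi(z)$. Traverse a branch upwards, let a dot denote the derivative in arclength, and define the angle $\psi\in(-\pi/2,\pi/2)$ by
$$ \dot z=r\cos\psi,\qquad r\dot\varphi=\sin\psi. $$
The slope of the branch is $m=d\varphi/dz=r^{-2}\tan\psi$.

A circle of geodesic curvature $k$ satisfies $\ddot x=-x+k\,x\times\dot x$, so $x\times\dot x+kx$ is constant. The vertical component gives
\begin{equation}\label{clairaut}
r\sin\psi=a-kz
\end{equation}
with a constant $a$. Put $w=\sin^2\psi$ and
$$ A=\frac zr(3-2w)\sin\psi-k,\qquad V=3-2w-6z^2(1-w)(1-2w). $$
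Differentiating \eqref{clairaut} and using $\dot r=-z\cos\psi$, we get $\dot\psi=A-(2z/r)\sin\psi\cos^2\psi$. With $V_w=\partial V/\partial w=6z^2(3-4w)-2$, the chain rule then gives
\begin{align}
\frac{dm}{dz}&=\frac{A}{r^3\cos^3\psi},\label{dm}\\
\dot A&=\frac{\sin\psi\cos\psi}{r^2}\,V+\frac{3z(1-2w)\cos\psi}{r}\,A,\label{dA}\\
\dot V&=-\frac{4z\cos^3\psi}{r}\big[3r^2(1-2w)+wV_w\big]+2V_w\sin\psi\cos\psi\,A.\label{dV}
\end{align}

We record some properties of the polynomial $V$ on $|z|\le1$, $0\le w\le1$. If $w\ge1/2$, then $V\ge1$. If $w\le1/2$, then $V$ decreases in $z^2$. In this range it equals $1+4w-4w^2$ at $z^2=1/3$, it equals $7w-6w^2$ at $z^2=1/2$, and it equals $-3+16w-12w^2$ at $z^2=1$. It follows that
\begin{equation}\label{band}
z^2\le1/3\quad\Longrightarrow\quad V\ge1,
\end{equation}
\begin{equation}\label{zero}
V=0\quad\Longrightarrow\quad z^2\ge1/2,\quad w<1/4,\quad V_w\ge4.
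\end{equation}
Also, $V=w=0$ implies $r^2=1/2$. Hence $z\cos^3\psi$ and the bracket in \eqref{dV} do not vanish on the compact set $\{V=0\}$. So there are absolute constants $c_1,C_1>0$ such that
\begin{equation}\label{trans}
|V|\le c_1\quad\Longrightarrow\quad|\dot V|\ge c_1/r-C_1|A|.
\end{equation}

The notions of length and curvature suited to \eqref{dio} are those invariant under $(\varphi,z)\mapsto(t\varphi,z/t)$. With $\gamma=|\sin\psi\cos\psi|^{1/2}$, they are
$$ |m|^{1/2}\,dz=\gamma\cdot(\text{arclength}),\qquad K=\frac{|dm/dz|}{|m|^{3/2}}=\frac{|A|}{\gamma^3}. $$
By \eqref{clairaut}, the quantities $w$, $A$, $V$, $m^2$, $(dm/dz)^2$ and $K^4$ are rational functions of $z$ of bounded degree. Thus any bounded number of inequalities on them and on $r$ defines a union of $O(1)$ intervals. We use this repeatedly.

For $0<\rho\le1$ and $m_0>0$, call the part $\Pi$ of a branch where $\rho/2<r\le\rho$ and $m_0/2<|m|\le m_0$ a \emph{piece}. On it,
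$$ \gamma\asymp\gamma_0:=\min\{m_0\rho^2,(m_0\rho^2)^{-1}\}^{1/2}. $$
We call $\tau=\rho\gamma_0$ the size of the piece. Summing over all dyadic $\rho\le1$ and $m_0$, we have
\begin{equation}\label{sizes}
\sum_{\rho,m_0}\tau^{1/3}\lesssim1.
\end{equation}

\begin{lemma}\label{sub}
There is an absolute $\lambda_0>0$ such that, for every piece and $0<\lambda\le\lambda_0$,
$$ \int_\Pi|m|^{1/2}dz\lesssim\tau,\qquad\int_{\Pi\cap\{K\le\lambda\}}|m|^{1/2}dz\lesssim\tau\lambda^{1/2}. $$
If the second integral is restricted to $z^2\le1/3$, it is $\lesssim\tau\lambda$.
\end{lemma}

\begin{proof}
The part of a circle within distance $O(\rho)$ of a pole has length $O(\rho)$, which gives the first bound. On $\Pi\cap\{K\le\lambda\}$ we have $|A|\lesssim\lambda\gamma_0^3$. We split this set into $O(1)$ arcs of two kinds.

Where $|V|\ge\lambda^{1/2}$ and $\lambda_0$ is small, the first term of \eqref{dA} dominates, so $|\dot A|\gtrsim\gamma_0^2\lambda^{1/2}/\rho^2$. Such an arc has length $\lesssim\gamma_0\rho^2\lambda^{1/2}\le\rho\lambda^{1/2}$. Where $|V|<\lambda^{1/2}$, \eqref{trans} gives $|\dot V|\gtrsim1/\rho$, and the length is again $\lesssim\rho\lambda^{1/2}$. Multiplying by $\gamma_0$ gives the second bound.

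If $z^2\le1/3$, then $|\dot A|\gtrsim\gamma_0^2/\rho^2$ by \eqref{band}, and the length is $\lesssim\rho\lambda$.
\end{proof}

\subsection{Upper Bounds: Proof of Theorems \ref{main} and \ref{three}}

\begin{proposition}\label{count}
Let $\Omega$ be a Boolean combination of at most ten caps. Then
$$ |\#(P\cap\Omega)-N\sigma(\Omega)|\lesssim N^{3/8}. $$
If $\Omega\subset\{z^2\le1/3\}$, the bound improves to $N^{1/3}$.
\end{proposition}

The first statement contains the upper bound of Theorem \ref{main}. For a cap $C$, the set $C\cap R_i$ is a Boolean combination of at most nine caps, and the square of the $i$-th coordinate is at most $1/3$ on it. Applying the second statement to each $P_i$ gives $\#(P^*\cap C)=N\sigma(C)+O(N^{1/3})$. This includes $C=\Sp$ and proves Theorem \ref{three}.

\begin{proof}
\emph{Reduction to a branch.} Cut $[-1,1]$ at the extreme heights of the bounding circles and at the heights where two of them meet. Over each of the $O(1)$ resulting intervals, the horizontal section of $\Omega$ is empty, full, or a union of $O(1)$ arcs whose endpoints move along fixed branches. The indicator function of an arc of $\mathbb{R}/\mathbb{Z}$ from $y_-$ to $y_+$ is
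$$ y_+-y_-+b(y-y_+)-b(y-y_-), $$
with suitable values of $b$ at the integers. By \eqref{clairaut}, the slope of a branch changes sign at most once, so $\varphi(z)$ has total variation $O(1)$. Hence the normalized lengths of the sections at the heights $z_n$ add up to $N\sigma(\Omega)+O(1)$. It remains to bound $O(1)$ sums
$$ \sum_{z_n\in J}b(n\alpha-f(n)),\qquad f(y)=\frac1{2\pi}\varphi\Big(1-\frac{2(y+\eta)}N\Big), $$
where $J$ is an interval over which a branch lies in the closure of $\Omega$. We have $|f'|=|m|/(\pi N)$ and $|f''|=2|dm/dz|/(\pi N^2)$. After cutting $J$ into $O(1)$ intervals, $f'$ is monotone.

\emph{Extreme ranges.} There are $O(N^{1/4})$ terms with $r\le N^{-3/8}$. Since $\int|m|\,dz\lesssim1$, there are $O(N^{1/4})$ terms with $|m|\ge N^{3/4}$. The range $|m|\le N^{-1/2}$ contributes $O(N^{1/4})$ by \eqref{flat} with $M=N^{-3/2}$. The rest is covered by $O(\log^2N)$ pieces with dyadic parameters, and on each we use Lemma \ref{saw} with $M=m_0/N$.

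\emph{One piece.} On an interval inside a piece we have
$$ XM^{1/2}\asymp N^{1/2}\int|m|^{1/2}dz. $$
If $\tau<N^{-1/4}$, then \eqref{flat} and Lemma \ref{sub} bound the contribution of the piece by
$$ N^{1/2}\tau+\log^2N\le N^{1/3}\tau^{1/3}+\log^2N. $$

Suppose now that $\tau\ge N^{-1/4}$, and let $\lambda_0N^{-1/4}\le\lambda\le\lambda_0$. The part where $K\le\lambda$ contributes $O(N^{1/2}\tau\lambda^{1/2}+\log^2N)$, by \eqref{flat} and Lemma \ref{sub}.

Where $K>\lambda$, we have $|f''|\gtrsim\lambda m_0^{3/2}N^{-2}\gtrsim N^{-3}$. We split this part according to the dyadic size $\Lambda\le1$ of $|f''|$ and apply \eqref{curved}. Where $|f''|\ge1$ we count the terms, of which there are at most $O(1+\int|f''|^{1/3})$. The terms $M^{3/4}\Lambda^{-1/2}$ form a geometric series with sum $O(N^{1/4}\lambda^{-1/2})$. For the terms $X\Lambda^{1/3}$, let $\ell$ be the total length in $z$ of the piece. Since $m$ has variation $O(m_0)$ on the piece, H\"older's inequality and Lemma \ref{sub} show that they add up to at most a constant times
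$$ N^{1/3}\int_\Pi\Big|\frac{dm}{dz}\Big|^{1/3}dz\lesssim N^{1/3}\ell^{2/3}m_0^{1/3}\lesssim N^{1/3}\tau^{2/3}. $$
The whole piece therefore contributes at most a constant times
$$ N^{1/2}\tau\lambda^{1/2}+N^{1/4}\lambda^{-1/2}+N^{1/3}\tau^{2/3}+\log^3N. $$
The choice $\lambda=\lambda_0N^{-1/4}/\tau$ makes the first two terms $O(N^{3/8}\tau^{1/2})$.

If $\Omega\subset\{z^2\le1/3\}$, the first term improves to $N^{1/2}\tau\lambda$. The choice $\lambda=\lambda_0N^{-1/6}\tau^{-2/3}$ then makes the first two terms $O(N^{1/3}\tau^{1/3})$. In both cases we sum over the pieces using \eqref{sizes}.
\end{proof}

\subsection{The Lower Bound: End of the Proof of Theorem \ref{main}}
\begin{proof}
\emph{The spirals.} By Dirichlet's theorem and \eqref{dio}, there are integers $p,q$ with $c_0\sqrt N\le q\le\sqrt N$ and $c_0N^{-1/2}\le|q\alpha-p|\le N^{-1/2}$. Put $m_*=-\pi N(\alpha-p/q)$. Then $\pi c_0\le|m_*|\le\pi/c_0$, and
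\begin{equation}\label{res}
e^{iq\varphi_n}=\omega\,e^{iqm_*z_n}
\end{equation}
with a unimodular constant $\omega$.

\emph{The circle.} Consider $V$ as a function of $z\in[0,1]$ along a spiral of slope $m_*$, that is, with $\tan\psi=m_*r^2$. It is positive at $z=0$ and equals $-3$ at $z=1$. At any zero, \eqref{zero} gives $\partial V/\partial z<0$ and $V_w>0$, while $w$ decreases with $z$. So the zero $z_*$ is unique and simple, and it depends smoothly on $m_*$. Let $r_*,\psi_*,w_*$ be the corresponding values.

Let $\mathcal{C}$ be the circle through the point $x_*$ of longitude $0$ and height $z_*$, with slope $m_*$ there and with curvature
$$ k=\frac{z_*}{r_*}(3-2w_*)\sin\psi_*. $$
Both $k$ and $a=r_*\sin\psi_*+kz_*$ are nonzero and have the sign of $\psi_*$. Moreover,
$$ a-k=\frac{\sin\psi_*}{r_*}(1-z_*)\big(1-2z_*(1-w_*)\big)\ne0, $$
because $2z_*(1-w_*)>3\sqrt2/4>1$ by \eqref{zero}. Thus $a\ne\pm k$, and by \eqref{clairaut} the circle avoids both poles.

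Consider the phase $\Phi=m_*z-\varphi$ on $\mathcal{C}$, which is smooth and defined modulo $2\pi$. At $x_*$ we have $m=m_*$ and $A=V=0$, and $\dot V\ne0$ by \eqref{trans}. By \eqref{dm} and \eqref{dA}, the first three derivatives of $\Phi$ vanish at $x_*$ and the fourth does not.

We claim that the first three derivatives vanish simultaneously nowhere else. At a critical point of $\Phi$ we have $\dot z\neq0$, so it lies on a branch and has slope $m_*$. If the next two derivatives vanish too, then $A=V=0$ there, and so $z=\pm z_*$. The other point of $\mathcal{C}$ at height $z_*$ has slope $-m_*$. A point at height $-z_*$ with slope $\pm m_*$ would give $|a+kz_*|=|a-kz_*|$ by \eqref{clairaut}, which is impossible as $ak\ne0$. This proves the claim.

Near $x_*$ we can change variables so that $\Phi=\Phi(x_*)\pm v^4$. A smooth cutoff to this neighborhood contributes a term of modulus $cq^{-1/4}+O(q^{-1/2})$, with $c>0$, to $\oint e^{iq\Phi}dz$. By van der Corput's lemma, the rest of the circle contributes $O(q^{-1/3})$; see \cite[Chapter VIII, \S1]{Stein} for both facts. All the data depend smoothly on $m_*$, which lies in a compact set. The estimates are therefore uniform, and
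\begin{equation}\label{osc}
\Big|\oint_{\mathcal{C}}e^{iq\Phi}\,dz\Big|\gtrsim q^{-1/4}.
\end{equation}

\emph{Rotating the cap.} Let $C$ be a cap bounded by $\mathcal{C}$, and let $C_\theta$ be its rotation by $\theta$ about the polar axis. Put $g(z)=\int_0^{2\pi}1_C(\varphi,z)e^{-iq\varphi}\,d\varphi$. Then $g$ vanishes outside the range of heights of $\mathcal{C}$. Inside that range it equals $(e^{-iq\varphi_-(z)}-e^{-iq\varphi_+(z)})/(iq)$, where $\varphi_\pm$ are the two branches. In particular, $e^{iqm_*z}g(z)$ has total variation $O(1)$. By \eqref{res},
\begin{align*}
\int_0^{2\pi}\big(\#(P\cap C_\theta)-N\sigma(C)\big)e^{iq\theta}\,d\theta
&=\omega\sum_ne^{iqm_*z_n}g(z_n)\\
&=\pm\frac{\omega N}{2iq}\oint_{\mathcal{C}}e^{iq\Phi}\,dz+O(1).
\end{align*}
With \eqref{osc}, this gives $ND_\infty(P)\gtrsim Nq^{-5/4}\asymp N^{3/8}$.
\end{proof}

\subsection{Transport: Proof of Theorem \ref{transport}}
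\begin{proof}
To a block $n_0\le n<n_1$ of indices we attach the band $1-2n_1/N\le z\le1-2n_0/N$. It contains the points of the block and has measure $(n_1-n_0)/N$. Split the indices into the blocks $2^j\le n+1<2^{j+1}$ with $2^{j+1}\le N/4$, their mirror images, and one middle block. Blocks of bounded length lie within $O(N^{-1/2})$ of a pole, together with their bands, and can be transported arbitrarily.

For a block of large length $L$ we have $r\asymp(L/N)^{1/2}$ on its band. Let $q'$ be the largest denominator of a convergent of $\alpha$ with $q'\le\sqrt L$, and let $q$ be the preceding one. By \eqref{dio}, each of them is followed by a denominator at most $1/c_0$ times as large. Hence $q\asymp q'\asymp\sqrt L$. Since $q$ and $q'$ are coprime and $L\ge qq'$, the block can be cut into sub-blocks of lengths $q$ and $q'$.

The longitudes in a sub-block of length $q$ lie within $2\pi/q$ of $q$ equally spaced longitudes, one for each. Cut the band of the sub-block along meridians into $q$ congruent cells centered at these longitudes. Each cell has measure $1/N$, and all of it lies within
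$$ O\Big(\frac rq+\frac q{Nr}\Big)=O(N^{-1/2}) $$
of its own point. The same holds for $q'$. This proves the bound for $W_\infty$.

For the separation, suppose that $x_i,x_j$ are at distance $\delta\le\varepsilon N^{-1/2}$, and let $h=|i-j|\ge1$. Along the geodesic between them $|\dot z|\le r$, so $2h/N\le(r(x_i)+\delta)\delta$. For small $\varepsilon$ this forces $r(x_i)\ge10\delta$. Then $\delta\gtrsim h/(Nr(x_i))$ and $\delta\gtrsim r(x_i)\|h\alpha\|$. Multiplying the two gives $\delta^2\gtrsim c_0/N$.
\end{proof}

\subsection{Integration: Proof of Theorem \ref{integration}}
\begin{proof}
We first show that smooth functions satisfy
\begin{equation}\label{smooth}
|\mathcal{E}(f)|\lesssim N^{-1}\|f\|_{L^\infty}+N^{-2}\|f\|_{H^4}.
\end{equation}
Take a smooth dyadic partition of unity depending only on $z$. It has two polar terms supported in $r\lesssim N^{-1/2}$, and terms $\chi_\rho$ supported on annuli $r\asymp\rho$ with $N^{-1/2}\lesssim\rho\le1$. By Theorem \ref{transport}, the polar terms contribute $O(N^{-1}\|f\|_{L^\infty})$.

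On an annulus we use the coordinates $(\varphi/2\pi,(1\mp z)/\rho^2)$. In them, $g=\chi_\rho f$ is a function on $\mathbb{T}\times\mathbb{R}$ with bounded support, and $P$ is part of a translated lattice. The dual lattice consists of the vectors
$$ \xi=\big(h,\pm\tfrac12N\rho^2(j-h\alpha)\big),\qquad h,j\in\mathbb{Z}. $$
Every nonzero $\xi$ has length $\gtrsim(N\rho^2)^{1/2}$. For $1\le|h|<N$ this follows from \eqref{dio}, and for other $h$ it is immediate. Poisson summation gives
$$ |\mathcal{E}(\chi_\rho f)|\lesssim\rho^2\sum_{\xi\ne0}|\widehat g(\xi)|\lesssim\rho^2(N\rho^2)^{-2}\|g\|_{H^4(\mathbb{T}\times\mathbb{R})}. $$
In these coordinates, the metric of the sphere divided by $\rho^2$ is smooth and nondegenerate, uniformly in $\rho$. Interpolating the intermediate derivatives, we get
$$ \|g\|_{H^4(\mathbb{T}\times\mathbb{R})}\lesssim\sup_{r\asymp\rho}|f|+\rho^3\|f\|_{H^4}. $$
Summing over $\rho$ proves \eqref{smooth}.

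If $\eta=1/2$, then $\mathcal{E}$ vanishes on affine functions of $z$. Subtracting one, we may assume that $f$ vanishes at both poles, so that $|f|\lesssim r\|\nabla f\|_{L^\infty}$. The same sum then gives
\begin{equation}\label{mid}
|\mathcal{E}(f)|\lesssim N^{-3/2}\|\nabla f\|_{L^\infty}+N^{-2}\|f\|_{H^4}.
\end{equation}

Now let $\|f\|_{H^s}=1$, and let $f_0$ be the part of $f$ of degree less than $\sqrt N$. Then $\|f_0\|_{H^4}\lesssim N^{2-s/2}$. By Sobolev embedding, $\|f_0\|_{L^\infty}\lesssim1$, and $\|\nabla f_0\|_{L^\infty}\lesssim1$ if $s>2$. Using \eqref{smooth} for $s\le2$ and \eqref{mid} for $2<s\le3$, we obtain $|\mathcal{E}(f_0)|\lesssim N^{-s/2}$.

Let $u$ be the part of $f$ with degrees in $[L,2L)$, where $L\ge\sqrt N$. It has mean zero, and
$$ |u(x_n)|^2\lesssim L^2\int_{B(x_n,1/L)}\big(|u|^2+L^{-4}|\nabla^2u|^2\big)\,d\sigma. $$
These balls have bounded overlap by Theorem \ref{transport}. Hence
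$$ |\mathcal{E}(u)|\lesssim N^{-1/2}L\|u\|_{L^2}\lesssim N^{-1/2}L^{1-s}. $$
The sum over dyadic $L\ge\sqrt N$ is $O(N^{-s/2})$.
\end{proof}

\subsection{Energy: Proof of Theorem \ref{energy}}
\begin{proof}
For $u>0$, let $G_u(x,y)=\exp(-uN|x-y|^2/4)$ and
$$ \Theta_N(u)=N\iint G_u\,d(\mu_P-\sigma)\,d(\mu_P-\sigma)=\frac1N\sum_{i,j}G_u(x_i,x_j)-\frac{1-e^{-uN}}u. $$
For a lattice $\Gamma$ of covolume $1$, let $\theta_\Gamma(u)=\sum_{v\in\Gamma}e^{-\pi u|v|^2}$. Write $\kappa_s=\pi^{s/2}/\mathit{\Gamma}(s/2)$, where $\mathit{\Gamma}(\cdot)$ is Euler's gamma function. The Mellin representation of $|v|^{-s}$ gives, for our range of $s$,
\begin{align*}
\frac{\sum_{i\ne j}|x_i-x_j|^{-s}-I_sN^2}{(4\pi)^{-s/2}N^{1+s/2}}&=\kappa_s\int_0^\infty\big(\Theta_N(u)-1_{s>0}\big)u^{s/2-1}\,du,\\
\zeta(\Gamma,s)&=\kappa_s\int_0^\infty\Big(\theta_\Gamma(u)-\frac1u-1_{s>0}\Big)u^{s/2-1}\,du.
\end{align*}
We compare the integrands by dominated convergence.

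For $u\ge1$, the separation of the points gives $|\Theta_N(u)-1|\lesssim1/u$. For $u\le1$, let $g_\ell$ be the eigenvalue of the kernel $G_u$ on spherical harmonics of degree $\ell$. Then
$$ \ell^2(\ell+1)^2|g_\ell|\le\|\Delta^2G_u(x,\cdot)\|_{L^1}\lesssim uN. $$
Theorem \ref{integration} with $s=2$ says that $\|\mu_P-\sigma\|_{H^{-2}}\lesssim1/N$. Hence $|\Theta_N(u)|\lesssim u$.

A nonzero vector $v\in\Gamma_n$ has $|v|^2\ge2c_0$ if $1\le|h|<N$, by \eqref{dio}, and $|v|\ge1$ otherwise. So $\theta_{\Gamma_n}(u)-1/u$ obeys the same two bounds as $\Theta_N(u)$, the second by Poisson summation. In particular, $Z_N(s)$ is bounded.

Fix $u$ and $\varepsilon>0$, and suppose that $r(x_n)\ge\varepsilon$. After magnification by $(N/4\pi)^{1/2}$, the points of $P$ in any fixed neighborhood of $x_n$ differ by $o(1)$ from an isometric copy of $\Gamma_n$. Separation controls the remaining terms, so $\sum_jG_u(x_n,x_j)=\theta_{\Gamma_n}(u)+o(1)$ uniformly in such $n$. The other $O(\varepsilon^2N)$ indices give bounded sums. Thus
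$$ \Theta_N(u)-\frac1N\sum_{n=1}^{N-1}\Big(\theta_{\Gamma_n}(u)-\frac1u\Big)\to0, $$
and the asymptotic formula follows.

Finally, let $c_0=1/3$ and $0<s<2$. The dual of $\Gamma=\Gamma_n$ is a rotation of $\Gamma$, so Poisson summation gives
\begin{align*}
\frac{\zeta(\Gamma,s)}{\kappa_s}&=-\frac2s-\frac2{2-s}+\int_1^\infty(\theta_\Gamma(u)-1)(u^{s/2-1}+u^{-s/2})\,du\\
&\le-4+2\sum_{v\ne0}\frac{e^{-\pi|v|^2}}{\pi|v|^2}.
\end{align*}
All nonzero vectors have length at least $\sqrt{2/3}$. By a packing argument, at most $(2j+3)^2-1$ of them have length less than $(j+1)\sqrt{2/3}$. The last sum is therefore at most
$$ \frac3{2\pi}\sum_{j\ge1}\big((2j+3)^2-1\big)e^{-2\pi j^2/3}<\frac32. $$
Hence $\zeta(\Gamma_n,s)\le-\kappa_s<0$.
\end{proof}

\subsection{The Flat Torus: Proof of Theorem \ref{torus}}
\begin{proof}
Let $F(N)=(N\log N)^{(d-1)/(2d)}$. We must achieve $|\#(Y\cap B)-N|B||\lesssim F(N)$. Suppose first that $N=R^d$ with $R\in\mathbb{N}$. Put $L=(\log N)^{1/d}$ and $\varepsilon=1/(RL)$, so that $F(N)=(RL)^{(d-1)/2}$. Let
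$$ Y=\{j/R+\varepsilon U_j:j\in(\mathbb{Z}/R\mathbb{Z})^d\}, $$
where the $U_j$ are independent and have a fixed smooth even density $\chi$ supported in the unit ball.

Let $B\subset\mathbb{R}^d$ be a ball of radius at most $1$, and let $Z_B$ be the number of points of the periodic extension of $Y$ in $B$. Since $|\widehat{1_B}(\xi)|\lesssim|\xi|^{-(d+1)/2}$, Poisson summation gives
$$ \big|\mathbb{E}Z_B-N|B|\big|\lesssim N\sum_{k\in\mathbb{Z}^d\setminus\{0\}}(R|k|)^{-(d+1)/2}|\widehat\chi(k/L)|\lesssim(RL)^{(d-1)/2}=F(N). $$

Now let the radius be at most $3/4$. The variable $Z_B$ is a sum of $N$ independent bounded terms. A term can be non-constant only if the corresponding point always lies within $2\varepsilon$ of $\partial B$ modulo $\mathbb{Z}^d$. Applying the last estimate to the two balls bounding this shell, we see that there are
$$ O(N\varepsilon+F(N))=O(R^{d-1}/L) $$
such terms. By Hoeffding's inequality, with probability at least $1-N^{-d-2}$,
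$$ |Z_B-\mathbb{E}Z_B|\lesssim\big(R^{d-1}L^{-1}\log N\big)^{1/2}=F(N). $$
So some realization satisfies this for all the $O(N^{d+1})$ balls with center in $(N^{-1}\mathbb{Z}/\mathbb{Z})^d$ and radius in $N^{-1}\mathbb{Z}\cap[0,3/4]$. Any ball of radius less than $1/2$ lies between two of these whose volumes differ by $O(1/N)$, where the smaller one may be empty. This settles the case $N=R^d$.

For general $N$, write $N=R^d+N'$ with $0\le N'\lesssim N^{1-1/d}$, and take the union of suitable sets of $R^d$ and $N'$ points, translated so as to be disjoint. The errors add. For large $N$ we have $F(N')\le F(N)/2$, and the theorem follows by induction.
\end{proof}

\end{document}
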